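\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem{prop}[thm]{Proposition}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\vp{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\allowdisplaybreaks
\title{Partitioning $L_p$ norms and continuous frames}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a subspace of $\ell_2$ on which every coordinate functional has small norm.
The solution of the Kadison-Singer problem shows that the coordinates can be split into
two sets, each carrying about half of the squared $\ell_2$ norm of every vector in $X$.
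We prove the corresponding theorem for the $\ell_p$ norm for all $0<p\leq 2$. The bounds
do not depend on the dimension, and one partition works for all $p$ in a given interval
$[p_0,2]$. For $p=1$ we obtain the optimal order of the error. We deduce that every
bounded continuous Parseval frame of a separable Hilbert space can be sampled so that
equal weights almost exactly reproduce all of these $L_p$ norms on the range of its
analysis operator. This extends the discretization theorem of Freeman and Speegle to
$0<p\leq 2$, and characterizes the separable subspaces of $L_p$ whose norm can be
discretized.
\end{abstract}

\thanks{2020 \textit{Mathematics Subject Classification}: 46B07, 46E30, 42C15, 11K38}

\maketitle

\section{Introduction}

In approximation theory and signal processing, a norm which is defined by an integral
usually has to be evaluated from a discrete set of function values, and one must decide
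which values to keep. Let $X$ be a linear space of functions on a measure space
$(\Omega,\mu)$, and let $0<p<\infty$ and $0<\vp<1$. The goal is to find sampling points
$(t_j)_{j\in J}\subseteq\Omega$ and a single weight $w>0$ such that
\begin{equation}\label{E:disc}
(1-\vp)\int_\Omega|f|^p\,d\mu\leq w\sum_{j\in J}|f(t_j)|^p\leq(1+\vp)\int_\Omega|f|^p\,d\mu
\quad\textrm{ for all }f\in X.
\end{equation}
When $\mu$ is a probability measure and $X$ has dimension $N$, this is the Marcinkiewicz
discretization problem, and one would like $w$ to be on the order of $1/N$. When $X$ is
infinite dimensional, even the existence of the points is in question.

For $p=2$ the natural hypothesis is the Nikol'skii-type inequality
\begin{equation}\label{E:Nik}
|f(t)|\leq\beta\|f\|_{L_2}\quad\textrm{ for all }f\in X\textrm{ and }t\in\Omega,
\end{equation}
and the theory rests on a partition theorem. Suppose that $X\subseteq\ell_2(I)$ and that
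$\|f\|_\infty^2\leq\delta\|f\|_2^2$ for all $f\in X$. Marcus, Spielman, and Srivastava
\cite{MSS15} solved the Kadison-Singer problem, in the form given by Weaver \cite{W04},
by proving that there is a partition $I=I_1\cup I_2$ such that
\begin{equation}\label{E:KS}
\Big(\frac12-\eta\Big)\sum_{i\in I}|f_i|^p\leq\sum_{i\in I_k}|f_i|^p
\leq\Big(\frac12+\eta\Big)\sum_{i\in I}|f_i|^p
\quad\textrm{ for all }f\in X,\ k=1,2,
\end{equation}
where $p=2$ and $\eta$ is on the order of $\sqrt\delta$. Other proofs have recently been
found \cite{AS26}\cite{EJ26}\cite{K26}. The essential point is that $\eta$ does not depend
on the dimension. This is what allowed Nitzan, Olevskii, and Ulanovskii \cite{NOU16} to
construct frames of exponentials on unbounded sets, and Freeman and Speegle \cite{FS19} to
solve the discretization problem for continuous frames. See also \cite{B24} and
\cite{LT22}.

Freeman and Ghoreishi \cite{FG23} investigated how much of this theory survives for
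$1\leq p<2$. One reason to ask is their theorem that sampling a continuous frame while
preserving stable phase retrieval forces the $L_1$ and $L_2$ norms to be discretized
together. They showed that the obvious analogue is false: there are subspaces of $L_p(\R)$
with $\|f\|_{L_\infty}\leq\|f\|_{L_p}$ which have no sampling sequence at all. In finite
dimensions much is now known. The logarithmic factors in the bounds of \cite{BLM89} and
\cite{T90} for the number of weighted points have been removed by Reis and Rothvoss
\cite{RR26} for $p=1$ and by Dai and Kosov \cite{DK26} for $1<p<2$, and equal weights are
obtained for $0<p\leq2$ in \cite{EW26}. These results select one set of points, whose size
is estimated by the dimension, as the theorem of Batson, Spielman, and Srivastava
\cite{BSS12} does for $p=2$. We are not aware of an earlier dimension-free partition
theorem of the form \eqref{E:KS} for any $p\neq2$.

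We prove such a theorem for the whole range $0<p\leq2$, under exactly the hypothesis of
\cite{MSS15}. In Section \ref{S:Lp} we show that for each $0<p_0\leq1$ there is one
partition which satisfies \eqref{E:KS} for all $p_0\leq p\leq2$, with
$\eta\leq C\delta^{1/\alpha}$, where $C$ and $\alpha$ depend only on $p_0$. We also
partition $I$ into on the order of $1/\delta$ sets, each of which discretizes all of these
norms. The exponent $1/\alpha$ given by our proof is small. In Section \ref{S:L1} we use
this result to obtain the optimal order $\eta\leq C\sqrt\delta$ for $p=1$.

In Section \ref{S:frames} we prove that \eqref{E:Nik} implies \eqref{E:disc} for all
$p_0\leq p\leq2$ at once, with $w$ on the order of $\beta^{-2}$, for every separable space
$X$ on a $\sigma$-finite measure space. Thus the positive theory does extend below $p=2$,
provided that point evaluations are still measured against the $L_2$ norm. Up to a change
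of measure this condition is also necessary, and the theorem fails for every $p>2$.

The main work is in Sections \ref{S:signs} and \ref{S:split}, and it does not use
\cite{MSS15}. We start from the signing principle behind the solution of the Koml\'os
problem by Guo, Fang, and Lu \cite{GFL26}, in the elementary form of Karingula and Lovett
\cite{KL26}. It reduces the problem to an estimate on average, with respect to an
arbitrary weight on the coordinates. We then divide the norm of $f$ among the dyadic levels
of that weight, with a total loss which does not depend on the number of levels. Each level
is treated with Maurey's empirical method \cite{P81} and with random Poisson sums, a device
which is classical in the theory of embeddings into $L_p$ \cite{BDK66}.

Scalars are complex throughout. The real case follows by complexification.

\section{Constructing signs from distributions}\label{S:signs}

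A partition into two sets is a choice of signs, and in this section we give a criterion
for finding signs in a convex set. For a finitely supported probability distribution
$\rho$ on $\R^d$ and $v\in\R^d$, let
$$\Delta(\rho,v)=\frac12\sum_x|\rho(x+v)-\rho(x)|.$$
We include the short proof of the following theorem, which is due to Karingula and Lovett.

\begin{thm}[\cite{GFL26}\cite{KL26}]\label{T:KL}
Let $\rho$ be a finitely supported probability distribution on $\R^d$ with mean $a$.
Suppose that $\Delta(\rho,6v_k)\leq1/3$ for $1\leq k\leq n$. Then there exists
$\omega\in\{-1,1\}^n$ such that $a+\sum_{k=1}^n\omega_kv_k\in\conv(\supp\rho)$.
\end{thm}

\begin{proof}
We use induction on $n$, for all $d$ simultaneously. The case $n=0$ is clear. Let $v=v_n$
and define a distribution on $\R^d\times\{0,1\}$ by
$$\rho'(x,0)=\tfrac12\max_\pm\rho(x\pm3v),\qquad\rho'(x,1)=\tfrac12\min_\pm\rho(x\pm3v).$$
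Its mean is $(a,b)$, where $b=\frac12(1-\Delta(\rho,6v))\geq1/3$. Sorting is a contraction
in $\ell_1$, so $\Delta(\rho',(u,0))\leq\Delta(\rho,u)$ for all $u$. By induction there is
$z=a+\sum_{k<n}\omega_kv_k$ with $(z,b)\in\conv(\supp\rho')$.

Write $(z,b)$ as a convex combination of points of $\supp\rho'$. The points $(x,1)$ have
total weight $b$, and for these both of $x\pm3v$ are in $\supp\rho$. For the points
$(x,0)$, at least one of $x\pm3v$ is in $\supp\rho$. Hence there is $|c|\leq1-b$ such that
$z+tv\in\conv(\supp\rho)$ for all $t\in[3c-3b,3c+3b]$. This interval has length at least
$2$ and meets $[-1,1]$, so it contains $1$ or $-1$.
\end{proof}

Let $Q=\{-3,-2,\dots,3\}$. A set $U\subseteq Q^n$ is \emph{increasing} if $x'\in U$
whenever $x\in U$, $x'\in Q^n$, and $x'\geq x$ in every coordinate. We call
$L\subseteq\R^n$ a \emph{raised set} if $L=g+U$, where $g\in[0,\infty)^n$ and $U$ is
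nonempty and increasing. We write $\overline L$ for the average of the points of $L$. Note
that $\overline L\geq\overline U\geq0$, and that a product of raised sets is a raised set.

\begin{prop}\label{P:raised}
Let $K\subseteq\R^n$ be convex, and let $\mathcal M$ be the convex hull of the points
$\overline L$, where $L$ ranges over the raised sets contained in $K$. Then the following
hold.
\begin{enumerate}
\item If $a\in\mathcal M$ and $a_k\leq1/14$ for all $k$, then there exists
$\omega\in\{-1,1\}^n$ such that both $a+\omega/6$ and $a-\omega/6$ are in $K$.
\item Let $\eta>0$. Suppose that for every $m\in\{2^{-j}:j\in\Z\}^n$ there is a raised set
$L\subseteq K$ with $\langle m,\overline L\rangle\leq\eta\sum_km_k$. Then there exists
$a\in\mathcal M$ with $a_k<3\eta$ for all $k$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\rho_L$ be the uniform distribution on a raised set $L=g+U$. Each line in the
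direction $e_k$ which meets $U$ does so in $\ell\in\{1,\dots,7\}$ consecutive points, and
the $k$th coordinates of these points have sum $\ell(7-\ell)/2$. Such a line contributes
$1/|U|$ to $\Delta(\rho_L,e_k)$. As $1\leq\ell/7+\ell(7-\ell)/6$, we get
$$\Delta(\rho_L,e_k)\leq\frac17+\frac{\overline U_k}3\leq\frac17+\frac{\overline L_k}3.$$
Under the hypothesis of (1), some convex combination $\rho$ of such distributions is
supported in $K$ and has mean $a$. By convexity, $\Delta(\rho,e_k)\leq1/7+a_k/3\leq1/6$.
Hence $\Delta(\rho\otimes\rho,(e_k,-e_k))\leq1/3$. Theorem \ref{T:KL} applied to
$\rho\otimes\rho$ and $v_k=(e_k,-e_k)/6$ now gives (1).

If the conclusion of (2) fails, then we can separate $\mathcal M$ from the open set
$(-\infty,3\eta)^n$. This gives a nonzero $m\geq0$ with
$\langle m,a\rangle\geq3\eta\sum m_k$ for all $a\in\mathcal M$. Choose $m'\geq m$ whose
coordinates are powers of $2$ and satisfy $\sum m_k'<3\sum m_k$. As
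$\mathcal M\subseteq[0,\infty)^n$, we have $\langle m',a\rangle>\eta\sum m_k'$ for all
$a\in\mathcal M$, which contradicts the hypothesis.
\end{proof}

\section{Splitting subspaces of $\ell_2^n$}\label{S:split}

We now prove one inequality from which the partition theorem for every exponent will follow
by integration. Fix $0<r\leq1$. In this section $C$ denotes a constant which depends only
on $r$ and may change from line to line. For $z\in\C$ let
$$\chi(z)=1-\cos(\re z)\qquad\textrm{ and }\qquad\psi(z)=\min(|z|^2,|z|^r).$$
We have
\begin{equation}\label{E:chi}
0\leq\chi(z)\leq2\min(1,\psi(z))\qquad\textrm{ and }\qquad
|\chi(z)-\chi(z')|\leq2\psi(z-z')^{1/2}.
\end{equation}
For a vector $v$ let $\|v\|_\psi=(\sum_k\psi(v_k))^{1/2}$. As $\psi(z)^{1/2}$ is an
increasing concave function of $|z|$, this quantity satisfies the triangle inequality.
Furthermore, $\|v\|_\psi\leq\|v\|_2$, and $\|\lambda v\|_\psi\leq\lambda^{r/2}\|v\|_\psi$
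for $0\leq\lambda\leq1$.

\begin{thm}\label{T:core}
Let $X\subseteq\C^n$ be a subspace such that $\|f\|_\infty^2\leq\delta\|f\|_2^2$ for all
$f\in X$. Then there exists $\omega\in\{-1,1\}^n$ such that
$$\Big|\sum_{k=1}^n\omega_k\chi(f_k)\Big|\leq C\delta^{r/168}\sum_{k=1}^n\psi(f_k)
\quad\textrm{ for all }f\in X.$$
\end{thm}

The proof will follow three lemmas, and we first describe the objects which they use. By
\eqref{E:chi} we may assume that $0<\delta<1$. Let $P$ be the orthogonal projection onto
$X$. The hypothesis says that $P_{kk}\leq\delta$, and after deleting the coordinates on
which $X$ vanishes we have $P_{kk}>0$ for all $k$. Let
$$\kappa=\delta^{1/2}\qquad\textrm{ and }\qquad\sigma=\kappa^{r/4}.$$

Fix a weight $m\in\{2^{-j}:j\in\Z\}^n$ and write $|m|=\sum_km_k$. Let
$I_j=\{k:m_k=2^{-j}\}$, where from now on $j$ ranges over the integers for which this set
is nonempty. Let $P_jv$ be the restriction of $Pv$ to $I_j$. The positive operator
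$T=P\operatorname{diag}(m)P$ satisfies
\begin{equation}\label{E:T}
\tr T\leq\delta|m|\qquad\textrm{ and }\qquad
\|P_jv\|_2^2\leq2^j\langle Tv,v\rangle\quad\textrm{ for all }v\in\C^n.
\end{equation}
We use $T$ to identify the directions, and the coordinates, which have little effect on
$I_j$. Let $\Pi_j$ be the spectral projection of $T$ for the interval $[0,\kappa2^{-j}]$,
and let
$$\tau_{j,i}=2^jT_{ii}>0\qquad\textrm{ and }\qquad\Lambda_j=\{i:\tau_{j,i}\leq\kappa\}.$$
The remaining directions and coordinates are counted by
$$d_j=\dim\ker\Pi_j+(n-|\Lambda_j|),\qquad
D_j=d_j\log(2/\sigma)+\sum_{i\in\Lambda_j}\tau_{j,i}^2.$$
Finally, for a pair $y=(b,s)\in\C^n\times\C^n$ let $f^y=P(b+s)$ and
$$\Psi_j(y)=\sum_{k\in I_j}\psi(f^y_k)+\frac1\kappa\|P_j\Pi_js\|_2^2
+\sum_{i\in\Lambda_j}\Big(\frac{\tau_{j,i}}\kappa\Big)^{r/4}|b_i|^r.$$
This is the share of the norm which we allow the level $I_j$ to use. The first lemma shows
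that the shares add up.

\begin{lem}\label{L:share}
The following hold.
\begin{enumerate}
\item $\sum_j2^{-j}D_j\leq C\sigma|m|$.
\item For each $f\in X$ there is a pair $y$ with $f^y=f$ and
$\sum_j\Psi_j(y)\leq C\sum_k\psi(f_k)$.
\item If $(y_l)$ is a finite sequence of pairs and the signs are independent and uniform,
then $\E\,\Psi_j(\sum_l\pm y_l)\leq\sum_l\Psi_j(y_l)$.
\end{enumerate}
\end{lem}

\begin{proof}
An eigenvalue or a diagonal entry $\lambda$ of $T$ is counted in $d_j$ only if
$2^{-j}<\lambda/\kappa$. Summing geometric series and using \eqref{E:T}, we get
$$\sum_j2^{-j}d_j\leq\frac{4\tr T}\kappa\leq4\kappa|m|,\qquad
\sum_j2^{-j}\sum_{i\in\Lambda_j}\tau_{j,i}^2
=\sum_iT_{ii}\sum_{j:\,i\in\Lambda_j}\tau_{j,i}\leq2\kappa|m|.$$
As $\kappa\leq\sigma^4$, this proves (1).

For (2), let $b$ consist of the coordinates of $f$ of modulus greater than $1$, and let
$s=f-b$. Then $\sum_i|b_i|^r+\|s\|_2^2=\sum_k\psi(f_k)$. Let $(s_l)$ be the coordinates of
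$s$ in an orthonormal eigenbasis of $T$, with eigenvalues $(\lambda_l)$. By \eqref{E:T},
$$\sum_j\|P_j\Pi_js\|_2^2\leq\sum_l|s_l|^2\sum_{j:\,2^j\lambda_l\leq\kappa}2^j\lambda_l
\leq2\kappa\|s\|_2^2.$$
For each $i$, the sum of $(\tau_{j,i}/\kappa)^{r/4}$ over those $j$ with $i\in\Lambda_j$ is
at most $(1-2^{-r/4})^{-1}$. Thus we have proven (2).

The function $\Psi_j$ is a sum of terms $h(|u(y)|^2)$, where $u$ is a linear functional and
$h$ is a nonnegative concave function with $h(0)=0$. Jensen's inequality and the
subadditivity of $h$ give (3).
\end{proof}

The next lemma shows that each share controls the entropy of the restrictions to its level.

\begin{lem}\label{L:cover}
For all $S>0$, the set $\{f^y|_{I_j}:\Psi_j(y)\leq S\}$ can be covered by at most
$\exp(C(\sigma S+D_j))$ balls of radius $5\sqrt{\sigma S}$ with respect to
$\|\cdot\|_\psi$.
\end{lem}

\begin{proof}
Write $\Lambda=\Lambda_j$ and $\tau_i=\tau_{j,i}$, and let $y=(b,s)$ satisfy
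$\Psi_j(y)\leq S$. For $i\in\Lambda$, round the real and imaginary parts of
$c_i=\tau_i^{1/2}b_i$ to adjacent integers, independently and without bias. This gives
random Gaussian integers $z_i$ such that
$$\E z_i=c_i,\qquad\E|z_i-c_i|^2\leq2\min(|c_i|,1)\leq2|c_i|^r,\qquad
\E|z_i|^r\leq(\E|z_i|)^r\leq2|c_i|^r.$$
Let $b_z=\sum_{i\in\Lambda}\tau_i^{-1/2}z_ie_i$ and
$\ell(z)=\sum_{i\in\Lambda}\tau_i^{-r/4}|z_i|^r$. We have $\|P_je_i\|_2^2\leq\tau_i\leq1$
by \eqref{E:T}. Hence, by independence,
$$\E\Big(\|P_j(b1_\Lambda-b_z)\|_2^2+\ell(z)\Big)
\leq4\sum_{i\in\Lambda}\tau_i^{r/4}|b_i|^r\leq4\sigma S.$$
Fix an outcome $z$ for which the sum on the left is at most $4\sigma S$. Since
$e^{-t}\leq Ct^{-8/r}$ for $t>0$, the number of possible $z$ is at most
\begin{equation}\label{E:count}
e^{4\sigma S}\sum_ze^{-\ell(z)}
\leq e^{4\sigma S}\prod_{i\in\Lambda}\Big(1+C\tau_i^2\sum_{z_i\neq0}|z_i|^{-8}\Big)
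\leq\exp(C(\sigma S+D_j)).
\end{equation}

Let $V$ be the image under $P_j$ of the span of $\ker\Pi_j$ and $(e_i)_{i\notin\Lambda}$.
Then $\dim V\leq d_j$, and $f^y|_{I_j}=v+e$, where $v\in P_jb_z+V$ and
$$\|e\|_\psi\leq\|P_j(b1_\Lambda-b_z)\|_2+\|P_j\Pi_js\|_2
\leq2\sqrt{\sigma S}+\sqrt{\kappa S}\leq3\sqrt{\sigma S}.$$
In particular, $\|v\|_\psi\leq4\sqrt S$.

For each $z$, consider a maximal subset of $\{v\in P_jb_z+V:\|v\|_\psi\leq4\sqrt S\}$ whose
mutual distances exceed $2\sqrt{\sigma S}$. Within this affine space, the balls of radius
$\sqrt{\sigma S}$ around its points are disjoint and lie in a ball of radius $9\sqrt S$.
Shrinking the larger ball about its center by the factor $(\sigma/81)^{1/r}$ places it
inside a ball of radius $\sqrt{\sigma S}$. Comparing volumes, the subset has at most
$(81/\sigma)^{2d_j/r}$ points. Together with \eqref{E:count}, this proves the lemma.
\end{proof}

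Lemma \ref{L:cover} concerns a single radius, and so it only gives an inequality with an
additive error. We remove this error by combining all of the vectors which violate the
desired inequality into one random vector.

\begin{lem}\label{L:level}
Let $0<\eta\leq1$ and $\gamma_j=\sigma/\eta+D_j/|I_j|$. The set
$$K_j=\Big\{x\in\R^{I_j}:\sum_{k\in I_j}x_k\chi(f^y_k)+\eta\Psi_j(y)\geq0
\textrm{ for all pairs }y\Big\}$$
contains a raised set $L_j$ such that
$$\frac1{|I_j|}\sum_{k\in I_j}(\overline{L_j})_k
\leq\eta+C\gamma_j^{1/4}+C\gamma_j^{1/16}\eta^{-1/4}.$$
\end{lem}

\begin{proof}
Write $\nu=|I_j|$ and $\gamma=\gamma_j$. All sums in $k$ are over $I_j$. Let $\xi$ be
uniformly distributed on $Q^{I_j}$ and let
$$Y(\xi)=\sup_y\Big(-\sum_k\xi_k\chi(f_k^y)-\eta\Psi_j(y)\Big)\geq0.$$
As $|\xi_k\chi(f_k^y)|\leq6$, only pairs with $\Psi_j(y)\leq S=6\nu/\eta$ affect the
supremum. Cover their restrictions as in Lemma \ref{L:cover}. By \eqref{E:chi} and
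Cauchy-Schwarz, replacing $f^y|_{I_j}$ by the center of its ball changes the sum by at most
$30\sqrt{\nu\sigma S}$. By Hoeffding's lemma, the expected maximum of the sum over $B$
centers is at most $6\sqrt{2\nu\log B}$. Therefore,
\begin{equation}\label{E:Y}
\E Y\leq C\sqrt{\nu(\sigma S+D_j)}\leq C\nu\gamma^{1/2}.
\end{equation}

We now fix $\xi$ and show that a small increase of its coordinates moves it into $K_j$.
Given finitely many pairs $y_l$ and numbers $c_l\geq0$, let
$$F_k=\sum_lc_l\chi(f_k^{y_l})\qquad\textrm{ and }\qquad G=\sum_lc_l\Psi_j(y_l).$$
Let $\theta=\gamma^{1/4}$ and let $\pi_l$ be independent Poisson variables with means
$\theta c_l$. Form a random pair $y$ by adding $\pi_l$ copies of $y_l$ for every $l$, each
copy with its own independent uniform sign. Then
$$\E\cos(\re f_k^y)=\prod_l\E\big(\cos(\re f_k^{y_l})\big)^{\pi_l}=e^{-\theta F_k},$$
and $\E\Psi_j(y)\leq\theta G$ by Lemma \ref{L:share}(3). Taking expectations in the
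definition of $Y(\xi)$ gives
$$-\sum_k\xi_k(1-e^{-\theta F_k})-\eta\theta G\leq Y(\xi).$$
If $\max_kF_k\leq1$ then $|1-e^{-\theta F_k}-\theta F_k|\leq\theta^2/2$. By homogeneity in
$(c_l)$, we conclude that in all cases
\begin{equation}\label{E:Z}
-\sum_k\xi_kF_k-\eta G\leq Z(\xi)\max_kF_k,\quad\textrm{ where }\quad
Z(\xi)=\frac{Y(\xi)}\theta+\frac32\theta\nu.
\end{equation}
By \eqref{E:Y} we have $\E Z\leq C\nu\gamma^{1/4}$.

Consider the simplex of all $g\in[0,\infty)^{I_j}$ with $\sum_kg_k=Z(\xi)$. Inequality
\eqref{E:Z} says that for each convex combination of the inequalities defining $K_j$, there
is a $g$ in the simplex such that $\xi+g$ satisfies that combination. By the minimax
theorem, one $g$ serves for any finite number of the inequalities. By compactness there is
$g(\xi)$ in the simplex with $\xi+g(\xi)\in K_j$.

It remains to make the increase independent of $\xi$. Let $q(\xi)$ be the integer vector
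with coordinates $\lfloor g_k(\xi)/\eta\rfloor$, let $\pi$ be its distribution, and let
$\zeta=\E Z/(\eta\nu)$. Then $\E\sum_kq_k(\xi)\leq\zeta\nu$. Geometric distributions
maximize the entropy on the nonnegative integers for a given mean, and so
\begin{equation}\label{E:ent}
\sum_q\pi(q)\log\frac1{\pi(q)}\leq\nu\big(\log(1+\zeta)+\zeta\log(1+1/\zeta)\big)
\leq2\nu\sqrt\zeta.
\end{equation}
For each $q$ with $\pi(q)>0$, let $g_q=(\eta(q_k+1))_{k\in I_j}$ and
$$U_q=\{x\in Q^{I_j}:x+g_q\in K_j\}.$$
Since $\chi\geq0$, the set $U_q$ is increasing and contains every $x$ with $q(x)=q$. Hence
it has probability at least $\pi(q)$. Jensen's inequality and Hoeffding's lemma give
$\exp(\lambda\sum_k(\overline{U_q})_k)\leq e^{9\lambda^2\nu/2}/\pi(q)$ for all $\lambda>0$.
Thus,
$$\sum_k(\overline{U_q})_k\leq\sqrt{18\nu\log(1/\pi(q))}.$$
Averaging over $q$ and using \eqref{E:ent}, we find a $q$ for which the raised set
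$L_j=g_q+U_q\subseteq K_j$ satisfies
$$\sum_k(\overline{L_j})_k\leq\nu\big(\eta+\eta\zeta+6\zeta^{1/4}\big).$$
As $\zeta\leq C\gamma^{1/4}/\eta$, this is the required estimate.
\end{proof}

We can now combine the levels.

\begin{proof}[Proof of Theorem \ref{T:core}]
Let $\eta=\sigma^{1/21}=\delta^{r/168}$, let $C_0$ be the constant in Lemma
\ref{L:share}(2), and consider the convex set
$$K=\Big\{x\in\R^n:\sum_kx_k\chi(f_k)+C_0\eta\sum_k\psi(f_k)\geq0
\textrm{ for all }f\in X\Big\}.$$
Note that $K$ does not depend on $m$. Given $m$, let $L$ be the product of the raised sets
$L_j$ from Lemma \ref{L:level}. Adding the inequalities which define the sets $K_j$ and
using Lemma \ref{L:share}(2), we get $L\subseteq K$.

The numbers $2^{-j}|I_j|/|m|$ sum to $1$. By Lemma \ref{L:share}(1), the average of
$\gamma_j$ with respect to them is at most $C\sigma/\eta=C\eta^{20}$. Jensen's inequality
gives
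$$\langle m,\overline L\rangle\leq\big(\eta+C\eta^5+C\eta^{5/4}\eta^{-1/4}\big)|m|
\leq C_1\eta|m|,$$
where $C_1$ depends only on $r$. If $C_1\eta>1/42$ then the theorem follows from
\eqref{E:chi}. Otherwise, Proposition \ref{P:raised} gives signs $\omega$ and a vector $a$
with $a_k<3C_1\eta$ such that $a\pm\omega/6\in K$. As $0\leq\chi\leq2\psi$, we obtain
$$\frac16\Big|\sum_k\omega_k\chi(f_k)\Big|\leq(6C_1+C_0)\eta\sum_k\psi(f_k)
\quad\textrm{ for all }f\in X.\qedhere$$
\end{proof}

\section{Partitioning the $\ell_p$ norm for $0<p\leq2$}\label{S:Lp}

In this section we pass from the function $\chi$ to the powers $|z|^p$. It is convenient to
go through functions which are quadratic near the origin, since these behave well in
infinite dimensions. For $t\geq0$ let
$\chi_0(t)=\frac1{2\pi}\int_0^{2\pi}\chi(te^{i\theta})\,d\theta$. Then
$\chi_0(t)\leq\min(t^2/4,2)$ for all $t$, and $\chi_0(t)\geq t^2/5$ for $t\leq1$. We let
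$\phi_2(z)=|z|^2$, and for $0<p<2$ we let
$$\phi_p(z)=\int_0^1\chi_0(u|z|)\frac{du}{u^{1+p}}
=|z|^p\int_0^{|z|}\chi_0(u)\frac{du}{u^{1+p}}.$$
Each $\phi_p$ is continuous and is bounded by a multiple of $|z|^2$. Hence
$f\mapsto\int\phi_p(f)$ is continuous on every $L_2$ space. Furthermore, there is a
constant $0<c_p<\infty$ such that
\begin{equation}\label{E:limit}
\lambda^{-p}\phi_p(\lambda z)\uparrow c_p|z|^p\quad\textrm{ as }\lambda\to\infty.
\end{equation}

\begin{thm}\label{T:part}
Let $0<p_0\leq1$ and $\alpha=336/p_0$. There exists $c>0$, depending only on $p_0$, such
that the following holds. Let $I$ be finite or countable and let $X\subseteq\ell_2(I)$ be a
subspace with $\|f\|_\infty^2\leq\delta\|f\|_2^2$ for all $f\in X$. Let $0<\vp<1$ and let
$R\geq1$ be a power of $2$ with $R\delta\leq c\vp^\alpha$. Then there is a partition
$(I_k)_{k=1}^R$ of $I$ such that for all $f\in X$, $1\leq k\leq R$, and $p_0\leq p\leq2$,
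\begin{enumerate}
\item $\displaystyle\frac{1-\vp}R\sum_{i\in I}|f_i|^p\leq\sum_{i\in I_k}|f_i|^p
\leq\frac{1+\vp}R\sum_{i\in I}|f_i|^p$,
\item $\displaystyle\frac{1-\vp}R\sum_{i\in I}\phi_p(f_i)\leq\sum_{i\in I_k}\phi_p(f_i)
\leq\frac{1+\vp}R\sum_{i\in I}\phi_p(f_i)$.
\end{enumerate}
The sums in \textup{(1)} are allowed to be infinite.
\end{thm}

\begin{proof}
By \eqref{E:limit} and monotone convergence, it suffices to prove (2). Constants in this
proof depend only on $p_0$.

Suppose first that $I$ is finite, and let $\omega$ be given by Theorem \ref{T:core} with
$r=p_0/2$. For $p_0\leq p<2$ we claim that
\begin{equation}\label{E:int}
\int_0^1\psi(uz)\frac{du}{u^{1+p}}\leq\Big(5+\frac{20}{p_0}\Big)\phi_p(z)
\quad\textrm{ for all }z\in\C.
\end{equation}
If $|z|\leq1$ then this holds because $\psi\leq5\chi_0$ on $[0,1]$. If $|z|>1$ then the
left side is at most $|z|^p(\frac1{2-p}+\frac2{p_0})$, whereas
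$\phi_p(z)\geq|z|^p/(5(2-p))$. This proves the claim.

We apply Theorem \ref{T:core} to $ue^{i\theta}f$, average over $\theta$, and integrate
against $u^{-1-p}\,du$ on $(0,1)$. By \eqref{E:int},
\begin{equation}\label{E:half}
\Big|\sum_i\omega_i\phi_p(f_i)\Big|\leq C\delta^{1/\alpha}\sum_i\phi_p(f_i)
\quad\textrm{ for all }f\in X.
\end{equation}
The same inequality holds for $p=2$, as we see by dividing by $u^2$ and letting $u\to0$
instead of integrating. Thus the two sets $\{i:\omega_i=\pm1\}$ each carry a fraction
$\frac12(1\pm C\delta^{1/\alpha})$ of every one of these sums.

We now repeat this on each part. Let $\eta_h=C(2^{h+1}\delta)^{1/\alpha}$, and choose $c$
so small that $\sum_{2^h<R}\eta_h\leq\vp/2$. Suppose that after $h$ steps each part carries
a fraction of every sum which lies between $2^{-h}\prod_{h'<h}(1-\eta_{h'})$ and
$2^{-h}\prod_{h'<h}(1+\eta_{h'})$. The first product is at least $1/2$. The case $p=2$
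therefore shows that the restriction of $X$ to each part satisfies our hypothesis with
$2^{h+1}\delta$ in place of $\delta$, and \eqref{E:half} gives the next step. After
$\log_2R$ steps we obtain (2).

Now let $I$ be infinite. Choose increasing finite dimensional subspaces $X_n$ whose union
is dense in $X$. Choose finite sets $I^n$ increasing to $I$ such that
$\|f|_{I^n}\|_2^2\geq\frac12\|f\|_2^2$ for all $f\in X_n$. After replacing $c$ by $c/2$,
the finite case gives a partition of $I^n$ which satisfies (2) for the restriction of
$X_n$. Along a subsequence, each $i\in I$ is eventually assigned to a fixed part. By
dominated convergence, the limiting partition satisfies (2) for all $f\in\bigcup X_n$, and
by continuity it does so for all $f\in X$.
\end{proof}

\section{Improving the partition for $p=1$}\label{S:L1}

For no value of $p$ can the error $\eta$ in \eqref{E:KS} be of smaller order than
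$\sqrt\delta$. This follows from a standard example. Let $I$ be the set of edges of the
complete graph on $N$ vertices, and let $X$ consist of the vectors $(h(u)-h(v))_{u<v}$, so
that $\delta=2/N$. Given signs on the edges, Khintchine's inequality gives disjoint vertex
sets $A$ and $B$ such that the signs between them have a sum of modulus at least
$cN^{3/2}$. Twice this sum is the signed size of the cut of $A$, plus that of $B$, minus
that of $A\cup B$. Taking $h$ to be the indicator of one of these three sets shows that
$\eta\geq c'\sqrt\delta$.

We now show that this order is attained for $p=1$. We use one part of the partition from
Theorem \ref{T:part} as a coarse model of $X$. On this model we place the product density
of \cite{GFL26}, and we sort its translates as in the proof of Theorem \ref{T:KL}.

\begin{thm}\label{T:L1}
There is a universal constant $C$ such that if $X\subseteq\C^n$ is a subspace with
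$\|f\|_\infty^2\leq\delta\|f\|_2^2$ for all $f\in X$, then there exists
$\omega\in\{-1,1\}^n$ with
$$\Big|\sum_{k=1}^n\omega_k|f_k|\Big|\leq C\sqrt\delta\,\|f\|_1
\quad\textrm{ for all }f\in X.$$
\end{thm}

\begin{proof}
We may assume that $\delta$ is smaller than a universal constant. Apply Theorem
\ref{T:part} with $p_0=1$, $\vp=1/2$, and $R$ on the order of $1/\delta$ with
$R\delta\leq1/2$. Any one of the parts $J$ satisfies
$$\|f|_J\|_1\leq C\delta\|f\|_1\qquad\textrm{ and }\qquad
\|f\|_\infty\leq\|f|_J\|_2\quad\textrm{ for all }f\in X.$$
Hence there are $u_k\in\C^J$ with $\|u_k\|_2\leq1$ such that $f_k=\langle f|_J,u_k\rangle$
for all $f\in X$ and $1\leq k\leq n$.

Let $H=\delta^{-1/2}$. Let $\rho_0$ be the probability density on $\C^J=\R^{2|J|}$ which is
the product of the densities $H^{-1}\cos^2(\pi t/(2H))$ on $[-H,H]$. The derivative of
$\sqrt{\rho_0}$ in a direction $u$ has $L_2$ norm $\pi\|u\|_2/(2H)$. By Cauchy-Schwarz,
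$\|\rho_0(\cdot+u)-\rho_0\|_{L_1}\leq\pi\|u\|_2/H$.

We define probability densities $\rho_k$ on $Q^k\times\C^J$ recursively. For
$x\in Q^{k-1}$ and $y\in\C^J$, let $(\rho_k(x,x_k,y))_{x_k\in Q}$ be the nondecreasing
rearrangement of $(\frac17\rho_{k-1}(x,y+lu_k))_{l\in Q}$. This does not change the
distribution of $x$. We claim that the following hold.
\begin{enumerate}
\item $\rho_k$ is nondecreasing in each of $x_1,\dots,x_k$.
\item $\sum_{x\in Q^k}\|\rho_k(x,\cdot+u)-\rho_k(x,\cdot)\|_{L_1}\leq\pi\|u\|_2/H$ for all
$u\in\C^J$.
\item If $\rho_k(x,y)>0$ then
$\re\langle f|_J,y\rangle\leq2H\|f|_J\|_1+\sum_{i\leq k}x_i|\re f_i|$ for all $f\in X$.
\end{enumerate}
These are true for $k=0$. Properties (1) and (2) pass from $k-1$ to $k$ because sorting
preserves order and is a contraction in $\ell_1$. If $\rho_k(x,x_k,y)>0$, then
$\rho_{k-1}(x,y+lu_k)>0$ for at least $4-x_k$ values of $l\in Q$. One of these satisfies
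$l\geq-x_k$ and one satisfies $l\leq x_k$. Given $f$, we may thus choose one with
$l\re f_k\geq-x_k|\re f_k|$, and (3) for $k-1$ gives (3) for $k$.

Let $\rho$ be the marginal of $\rho_n$ on $Q^n$. Applying (3) to $f$ and $-f$, we see that
$\rho$ is supported in the convex set
$$K=\Big\{x:\sum_kx_k|\re f_k|+2H\|f|_J\|_1\geq0\textrm{ for all }f\in X\Big\}.$$
By (1), $\rho$ is a convex combination of uniform distributions on increasing subsets of
its support. The largest and smallest of seven numbers differ by at most the sum of the
moduli of their six consecutive differences. By (2), the probabilities of $x_k=3$ and
$x_k=-3$ thus differ by at most $6\pi/(7H)$. Together with (1), this shows that the mean
$a$ of $\rho$ satisfies $a_k\leq36\pi/(7H)\leq17\sqrt\delta$.

Proposition \ref{P:raised}(1) now gives signs $\omega$ such that for all $f\in X$,
$$\frac16\Big|\sum_k\omega_k|\re f_k|\Big|\leq17\sqrt\delta\|f\|_1+2H\|f|_J\|_1
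\leq C\sqrt\delta\|f\|_1.$$
We finish by applying this to $e^{i\theta}f$ and averaging over $\theta$.
\end{proof}

Theorem \ref{T:L1} and \cite{MSS15} give the optimal order for $p=1$ and $p=2$. We have
not obtained it for the other exponents.

\begin{prob}
Does \eqref{E:KS} hold with $\eta\leq C_p\sqrt\delta$ for every $0<p\leq2$?
\end{prob}

\section{Sampling continuous frames in $L_p$}\label{S:frames}

We now apply the partition theorem to discretization. A weakly measurable family
$(x_t)_{t\in\Omega}$ in a separable Hilbert space $H$ is a \emph{continuous Parseval frame}
if its analysis operator $x\mapsto(\langle x,x_t\rangle)_{t\in\Omega}$ is an isometry from
$H$ into $L_2(\Omega)$. The range of this operator satisfies \eqref{E:Nik} exactly when
$\|x_t\|\leq\beta$ for all $t$. Freeman and Speegle proved the following, which we do not
use but state for comparison.

\begin{thm}[\cite{FS19}]
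There are universal constants $A,B>0$ such that every continuous Parseval frame
$(x_t)_{t\in\Omega}$ with $\|x_t\|\leq1$ has a sampling $(x_{t_j})_{j\in J}$ which is a
frame with bounds $A$ and $B$.
\end{thm}

We show that the sampling can be chosen to preserve the $L_p$ norms of the frame
coefficients as well.

\begin{thm}\label{T:frame}
Let $0<p_0\leq1$ and $\alpha=336/p_0$. There exists $c>0$, depending only on $p_0$, such
that the following holds. Let $(\Omega,\mu)$ be $\sigma$-finite and let
$X\subseteq L_2(\Omega)$ be a separable linear space of measurable functions which
satisfies \eqref{E:Nik}. Let $0<\vp<1$ and $0<w\leq c\vp^\alpha\beta^{-2}$. Then there is a
finite or infinite sequence $(t_j)_{j\in J}\subseteq\Omega$ such that
$$(1-\vp)\int_\Omega|f|^p\,d\mu\leq w\sum_{j\in J}|f(t_j)|^p
\leq(1+\vp)\int_\Omega|f|^p\,d\mu$$
for all $f\in X$ and all $p_0\leq p\leq2$. The integrals are allowed to be infinite.
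\end{thm}

\begin{proof}
After multiplying $\mu$ and $w$ by $\beta^2$, we may assume that $\beta=1$. Then
$\|f\|_{L_2}^2\leq\|f\|_{L_2}^{2-p}\int|f|^p\,d\mu$, and hence
\begin{equation}\label{E:2p}
\|f\|_{L_2}^p\leq\int_\Omega|f|^p\,d\mu\quad\textrm{ for all }f\in X,\ 0<p\leq2.
\end{equation}

We first reduce to an atomic measure. Let $x_t$ be the vector in the completion $H$ of $X$
which represents evaluation at $t$. As $H$ is separable, $t\mapsto x_t$ is Borel
measurable. Divide $\Omega$ into sets of finite measure, and subdivide each of them
according to a sufficiently fine countable Borel partition of $H$. After discarding null
sets, we obtain a countable partition $(\Omega_i)$ with $0<\nu_i=\mu(\Omega_i)<\infty$,
points $s_i\in\Omega_i$, and numbers $0<\theta_i\leq1$ such that
$$\|x_t-x_{s_i}\|\leq\theta_i\textrm{ for all }t\in\Omega_i\qquad\textrm{ and }\qquad
\sum_i\nu_i\theta_i^{p_0}\leq(\vp/20)^2.$$
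For $f\in X$ let $f_i=f(s_i)$ and $\tilde f=\sum_if_i1_{\Omega_i}$. For $p_0\leq p\leq2$ we
have $\int|f-\tilde f|^p\,d\mu\leq(\vp/20)^2\|f\|_{L_2}^p$. By \eqref{E:2p}, together with
Minkowski's inequality for $p\geq1$ and subadditivity for $p<1$,
\begin{equation}\label{E:atomic}
\Big(1-\frac\vp4\Big)\int_\Omega|f|^p\,d\mu\leq\sum_i\nu_i|f_i|^p
\leq\Big(1+\frac\vp4\Big)\int_\Omega|f|^p\,d\mu.
\end{equation}
In particular, $\sup_i|f_i|^2\leq2\sum_i\nu_i|f_i|^2$.

Choose increasing finite dimensional subspaces $X_n$ whose union $X_\infty$ is dense in
$X$. As $X_\infty$ has a countable algebraic basis, there are numbers $h_i>0$ such that
$\sum_i\nu_ih_i<\infty$ and, if the partition is infinite, $|f_i|^2/h_i\to0$ for every
$f\in X_\infty$. We will use these numbers to keep mass from escaping to infinity.

For each $n$, choose a power of two $R_n$ and a finitely supported sequence
$0\leq\nu_i^n\leq\nu_i$ of integer multiples of $w/R_n$, in such a way that
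$\nu_i^n\to\nu_i$ for each $i$ and
$$\sum_i\nu_i^n|f_i|^2\geq\frac12\sum_i\nu_i|f_i|^2\quad\textrm{ for all }f\in X_n.$$
Repeat each index $i$ exactly $\nu_i^nR_n/w$ times. On the resulting finite set, the space
$X_n$ satisfies the hypothesis of Theorem \ref{T:part} with $\delta=4w/R_n$. If $c$ is
small enough, then we may apply that theorem with $R=R_n$ and accuracy $\vp/4$. Choose a
part on which the sum of the numbers $h_i$ is smallest, and let $a_i^n$ be the number of
copies of $i$ in this part. Then
\begin{equation}\label{E:tight}
w\sum_ia_i^nh_i\leq\sum_i\nu_ih_i,
\end{equation}
and for all $f\in X_n$ and $p_0\leq p\leq2$,
\begin{equation}\label{E:approx}
\Big(1-\frac\vp4\Big)\sum_i\nu_i^n\phi_p(f_i)\leq w\sum_ia_i^n\phi_p(f_i)
\leq\Big(1+\frac\vp4\Big)\sum_i\nu_i^n\phi_p(f_i).
\end{equation}

By \eqref{E:tight}, we may pass to a subsequence along which $a_i^n$ converges to an
integer $a_i$ for every $i$. If $f\in X_\infty$ then $\phi_p(f_i)/h_i\to0$, and so
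\eqref{E:tight} shows that the tails of $\sum_ia_i^n\phi_p(f_i)$ are small uniformly in
$n$. Thus \eqref{E:approx} holds for all $f\in X_\infty$ with $a_i$ and $\nu_i$ in place of
$a_i^n$ and $\nu_i^n$.

Any $f\in X$ is the limit, in $L_2(\nu)$ and pointwise, of a sequence from $X_\infty$. By
the case $p=2$, this sequence is Cauchy in $L_2(a)$, and hence converges to $f$ there as
well. The inequality therefore extends to all $f\in X$ by continuity. By \eqref{E:limit},
it remains true with $|z|^p$ in place of $\phi_p(z)$. We let $(t_j)_{j\in J}$ list each
point $s_i$ exactly $a_i$ times, and the theorem follows from \eqref{E:atomic}.
\end{proof}

The restriction $p\leq2$ is necessary. Let $X$ be the span of the coordinate functions
$r_1,\dots,r_N$ on $\{-1,1\}^N$ with the uniform probability measure, so that
$\beta^2=N$. For any point $t$, the function $f=\sum_kr_k(t)r_k$ has $f(t)=N$, whereas
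$\|f\|_{L_p}\leq B_p\sqrt N$ by Khintchine's inequality. Hence \eqref{E:disc} forces
$w\leq2B_p^pN^{-p/2}$, which is of smaller order than $\beta^{-2}$ when $p>2$.

By the examples in \cite{FG23}, boundedness of the point evaluations with respect to the
$L_p$ norm does not imply that a space can be discretized when $1\leq p<2$. Theorem
\ref{T:frame} identifies the condition which does. The case $p=2$ of the following result
is the characterization in \cite{FS19}.

\begin{cor}
Let $0<p\leq2$, let $(\Omega,\mu)$ be a measure space in which singletons are measurable,
and let $X\subseteq L_p(\mu)$ be a separable linear space of measurable functions. The
following are equivalent.
\begin{enumerate}
\item There are a sequence $(t_j)_{j\in J}\subseteq\Omega$ and constants $A,B>0$ such that
$$A\|f\|_{L_p(\mu)}^p\leq\sum_{j\in J}|f(t_j)|^p\leq B\|f\|_{L_p(\mu)}^p
\quad\textrm{ for all }f\in X.$$
\item There are a $\sigma$-finite measure $\nu$ on $\Omega$, a set $\Omega_0$ of full
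$\nu$-measure, and $\beta>0$ such that $\|\cdot\|_{L_p(\nu)}$ and $\|\cdot\|_{L_p(\mu)}$
are equivalent on $X$, and
$$\sup_{t\in\Omega_0}|f(t)|\leq\beta\|f\|_{L_2(\nu)}<\infty\quad\textrm{ for all }f\in X.$$
\end{enumerate}
\end{cor}

\begin{proof}
Assume (1) and discard the points at which all of $X$ vanishes. Each remaining point is
repeated only finitely often. Then (2) holds with $\nu=\sum_j\delta_{t_j}$,
$\Omega_0=\{t_j:j\in J\}$, and $\beta=1$.

Assume (2). As in \eqref{E:2p}, we have
$\|f\|_{L_2(\nu)}^p\leq\beta^{2-p}\|f\|_{L_p(\nu)}^p$ for all $f\in X$. Thus $X$ is
separable in $L_2(\nu)$, and Theorem \ref{T:frame} applied on $(\Omega_0,\nu)$ gives (1).
\end{proof}

Theorem \ref{T:frame} requires no decay or regularity of the reproducing kernel, as the
following two examples illustrate. The first extends the theorem of \cite{NOU16} to $p<2$.
We normalize the Fourier transform with the kernel $e^{-2\pi it\cdot\xi}$.

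\begin{cor}
Let $p_0$, $\alpha$, and $c$ be as in Theorem \ref{T:frame}, and let $0<\vp<1$. In each of
the following cases there is one sequence of points which satisfies \eqref{E:disc} for all
$p_0\leq p\leq2$.
\begin{enumerate}
\item $S\subseteq\R^d$ is any set of finite positive measure, $X$ consists of the
continuous functions in $L_2(\R^d)$ whose Fourier transforms vanish off $S$, and
$w=c\vp^\alpha/|S|$.
\item $g\in L_2(\R^d)$ is any window of norm one, $X\subseteq L_2(\R^{2d})$ is the range of
the short time Fourier transform with window $g$, and $w=c\vp^\alpha$.
\end{enumerate}
\end{cor}

\begin{proof}
By Cauchy-Schwarz and Plancherel's theorem, \eqref{E:Nik} holds with $\beta^2=|S|$ in the
first case and with $\beta=1$ in the second.
\end{proof}

\end{document}
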